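# When finite nuclear dimension implies finite decomposition rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize finite decomposition rank for all separable C\*-algebras. It is equivalent to finite nuclear dimension together with quasidiagonality of all irreducible representations and of all densely finite traces on ideals. In that case $\mathrm{dr}\,A\le 2\dim_{\rm nuc}A+1$. If all quotients satisfy the UCT, the tracial condition can be replaced by the vanishing of a real-valued index. As an application, we find a polycyclic group of exponential growth whose C\*-algebra has finite decomposition rank, disproving a conjecture of Eckhardt and Wu.

## 1. Introduction

Recall that $\dim_{\rm nuc}A\le n$ if $\mathrm{id}_A$ is a point-norm limit of maps $\varphi\psi$, where $\psi:A\to F=F^0\oplus\dots\oplus F^n$ is completely positive and contractive (c.p.c.), $F$ is finite-dimensional, and each $\varphi|_{F^i}$ is c.p.c. order zero. If $\varphi$ can also be chosen contractive, then $\mathrm{dr}\,A\le n$.

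For nuclear dimension the maps $\psi$ can be taken asymptotically order zero [WZ10, Prop. 3.2]. For decomposition rank they can be taken asymptotically multiplicative [KW, Prop. 5.1]. The same distinction separates the order zero inductive systems of Courtney and Winter [CW1, CW2] from the NF systems of Blackadar and Kirchberg. The question of when one can pass from the first kind of approximation to the second goes back to [WZ10].

**Previous results.** Finite decomposition rank implies *strong quasidiagonality*: every irreducible representation is a quasidiagonal set of operators [KW, Thm. 5.3]. It also implies that all tracial states are quasidiagonal [BBSTWW]. Converses were known for two broad classes.

- A simple unital algebra of finite nuclear dimension has finite decomposition rank exactly when it and all its traces are quasidiagonal [CETWW]. See [CE] for the non-unital simple case.
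- A nuclear $\mathcal O_\infty$-stable algebra has finite decomposition rank exactly when all its quotients are quasidiagonal [BGSW].

On the nuclear dimension side, a recent preprint [OAI] proves $\dim_{\rm nuc}(A\otimes\mathcal Z)\le1$ for every separable nuclear $A$.

**New results.** We assume neither simplicity nor tensorial absorption. Throughout, $A$ is separable and unital. Both dimensions are unchanged by unitization, so non-unital algebras are covered by applying the results to their unitizations.

A *trace on an ideal* is a pair $(I,\tau)$, where $I\subset A$ is a closed ideal and $\tau$ is a densely finite lower semicontinuous trace on $I$. Put $N_\tau=\{a\in I:\tau(a^*a)=0\}$.

**Definition 1.1.** The trace $\tau$ is *quasidiagonal relative to $A$* if there are c.p.c. maps $\sigma_k:A\to M_{r_k}$ and positive integers $m_k$ such that

1. $\|\sigma_k(ab)-\sigma_k(a)\sigma_k(b)\|\to0$ for $a,b\in A$;
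2. $\|\sigma_k(a)\|\to0$ for $a\in N_\tau$;
3. $m_k^{-1}\mathrm{Tr}((\sigma_k(a)-\varepsilon)_+)\to\tau((a-\varepsilon)_+)$ for $a\in I_+$ and $\varepsilon>0$.

We say that $A$ has *property (Q)* if it is strongly quasidiagonal and every trace on an ideal is quasidiagonal relative to $A$.

For a tracial state on $I=A$, conditions 1–3 express the usual quasidiagonality of the induced trace on $A/N_\tau$.

**Theorem A.** *We have $\mathrm{dr}\,A<\infty$ if and only if $\dim_{\rm nuc}A<\infty$ and $A$ has (Q). In that case $\mathrm{dr}\,A\le2\dim_{\rm nuc}A+1$.*

Define the *index* of $(I,\tau)$ as the composition
$$\mathrm{ind}_\tau:K_1(A/I)\xrightarrow{\ \partial\ }K_0(I)\xrightarrow{\ \tau_*\ }\mathbb R .$$

**Theorem B.** *Suppose every quotient of $A$ satisfies the UCT. Then $\mathrm{dr}\,A<\infty$ if and only if $\dim_{\rm nuc}A<\infty$, $A$ is strongly quasidiagonal, and $\mathrm{ind}_\tau=0$ for every trace on an ideal.*

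Example 8.1 shows that the index condition does not follow from the necessary conditions listed above.

Eckhardt and Wu conjectured that a finitely generated elementary amenable group is virtually nilpotent if and only if its C\*-algebra has finite decomposition rank [EW, Conjecture II]. According to [STW], no finitely generated example without polynomial growth was known; see also [EM, Question 5.3].

**Theorem C.** *Let $\mathcal O$ be the ring of integers of a totally real cubic field, and $\Gamma$ its group of totally positive units. Then $G=\mathcal O\rtimes\Gamma\cong\mathbb Z^3\rtimes\mathbb Z^2$ is polycyclic of exponential growth, and $\mathrm{dr}\,C^*(G)<\infty$.*

The main step is a structure theorem for order zero maps, which needs no dimension hypothesis.

**Theorem D.** *Let $A$ be nuclear with (Q), and let $\psi_k:A\to F_k$ be asymptotically order zero c.p.c. maps into finite-dimensional algebras. For $\nu=0,1$ there are finite-dimensional algebras $G_k^\nu$, asymptotically multiplicative u.c.p. maps $\sigma_k^\nu:A\to G_k^\nu$, and c.p.c. order zero maps $\chi_k^\nu:G_k^\nu\to F_k$, such that*
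$$\|\psi_k(a)-\chi_k^0\sigma_k^0(a)-\chi_k^1\sigma_k^1(a)\|\to0\qquad(a\in A).$$

Here is the idea. An order zero map is a representation multiplied by a commuting positive element $g$, and we want to cut $g$ into spectral projections that still commute with the representation. Quasidiagonality of traces gives such cuts up to errors whose rank is negligible at every scale. Strong quasidiagonality provides small subrepresentations that absorb these errors. The second summand pays for removing those subrepresentations from $g$.

We do not claim that the bound in Theorem A is optimal.

## 2. Ranks in an ultrapower

For positive $x,y$ and a lower semicontinuous trace $\tau$, [KR02, Lemma 2.2] gives
$$\|x-y\|<\delta\ \Longrightarrow\ \tau((x-\varepsilon-\delta)_+)\le\tau((y-\varepsilon)_+)\qquad(\varepsilon\ge0).\tag{2.1}$$
So condition 3 of Definition 1.1 need only be checked on a countable dense set of pairs $(a,\varepsilon)$.

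Fix a free ultrafilter $\omega$ and a separable infinite-dimensional Hilbert space $H$. Let $D=K(H)_\omega\subset\mathfrak B=B(H)_\omega$ be the norm ultrapowers. The ideal $D$ has real rank zero. We form direct sums using $H\oplus H\cong H$.

A sequence of finite-rank operators has a rank in the totally ordered set $\mathbf N=\{0,1,\dots\}^{\mathbb N}/\omega$. For $n,m\in\mathbf N$, write $n=O(m)$ if $n\le jm$ for some integer $j$. Write $n\ll m$ if $jn\le m$ for every integer $j$. We always have $n\ll m$ or $m=O(n)$.

Define closed ideals of $\mathfrak B$ by
$$D_m=\overline{\{\text{elements of rank }O(m)\}},\qquad D_m^0=\overline{\{\text{elements of rank}\ll m\}}.$$
A projection of rank $n$ lies in $D_m$ exactly when $n=O(m)$, and in $D_m^0$ exactly when $n\ll m$. If $n\ll m$, then $D_n\subset D_m^0$. For $m=(m_k)\ne0$,
$$\tau_m(x)=\sup_{\varepsilon>0}\ \lim_{k\to\omega}m_k^{-1}\mathrm{Tr}((x_k-\varepsilon)_+)$$
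is a densely finite lower semicontinuous trace on $D_m$, with null ideal $D_m^0$.

**Saturation.** We repeatedly use Kirchberg's $\varepsilon$-test [KR14, Lemma 3.1]. Consider countably many conditions $\lim_\omega f_k(\xi_k)=0$ on an unknown sequence $(\xi_k)$. If every finite set of them can be satisfied to arbitrary accuracy, then all can be satisfied exactly.

Our unknowns are sequences of integers, of contractions, or of c.p.c. maps into $K(H)$. Admissible conditions include norm identities, limits of normalized traces, and bounds on singular values. In particular "$x\in D_m^0$" is admissible. It says that for each $j$, the $(\lfloor m_k/j\rfloor+1)$-th singular value of $x_k$ tends to $0$ along $\omega$. Saturation for integers gives
$$x\in D_m^0\ \Longrightarrow\ x\in D_n^0\text{ for some }n\ll m.\tag{2.2}$$

**Test pairs.** Every separable C\*-algebra $C$ has a sequence of pairs of positive contractions $(c_i,c_i')$, with $c_i'c_i=c_i$, such that for every closed ideal $J$ the set $\{c_i:c_i'\in J\}$ has dense span in $J$. To get one, take the pairs $((b-\varepsilon)_+,f_\varepsilon(b))$. Here $b$ runs through a countable dense set of positive contractions, $\varepsilon$ is rational, and $f_\varepsilon$ is $0$ on $[0,\varepsilon/2]$ and $1$ on $[\varepsilon,1]$.

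If $x,x'\in D$ are positive contractions with $x'x=x$, then the projection $r=(1_{[1/2,1]}(x_k'))_k$ satisfies
$$rx=x,\qquad r\le2x'.\tag{2.3}$$

**Definition 2.1.** Let $\alpha:C\to D$ be c.p.c. and $\beta:C\to D$ a $*$-homomorphism. Write $\alpha\ll\beta$ if $\alpha(\beta^{-1}(D_m))\subset D_m^0$ for all $m\in\mathbf N$.

For fixed $\beta$ this is an admissible condition on $\alpha$. Indeed, let $m_i$ be the rank of the projection (2.3) for the pair $\beta(c_i),\beta(c_i')$. Then $\beta(c_i)\in D_{m_i}$, and $\beta(c_i')\in D_m$ implies $m_i=O(m)$. Hence $\alpha\ll\beta$ if and only if $\alpha(c_i)\in D^0_{m_i}$ for all $i$.

## 3. Small maps are compressions

The next lemma is an ideal-related version of the excision argument of Matui and Sato [MS].

It uses the following Hahn–Banach theorem [KR05, Thm. 4.2]. Let $C$ be separable and nuclear. Let $\mathcal K$ be a convex cone of c.p. maps $C\to D$ that is closed under
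$$\gamma\mapsto\sum_{i,j}d_i^*\gamma(c_i^*\,\cdot\,c_j)d_j\qquad(c_i\in C,\ d_i\in D).$$
Then a c.p. map $\alpha$ lies in the point-norm closure of $\mathcal K$ provided that, for each $c\ge0$, $\alpha(c)$ lies in the closed ideal generated by $\{\gamma(c):\gamma\in\mathcal K\}$.

**Lemma 3.1.** *If $C$ is separable and nuclear and $\alpha\ll\beta$, then $\alpha=s^*\beta(\cdot)s$ for a contraction $s\in D$.*

*Proof.* Let $\mathcal K$ consist of the finite sums of maps
$$\gamma(c)=\sum_{i,j}\rho(c_i^*cc_j)\,d_i^*d_j .$$
Here $c_i\in C$ are arbitrary, $d_i\in rD$ for a projection $r$ of some rank $m$, and $\rho$ is a pure state vanishing on $\beta^{-1}(D_m)$. This cone has the required invariance.

Let $c\ge0$, and let $r$ be a projection of rank $m\neq0$ in the ideal generated by $\alpha(c)$. Then $\beta(c)\notin D_m$, since otherwise $r\in D_m^0$. Choose a pure state $\rho$ vanishing on $\beta^{-1}(D_m)$ with $\rho(c)>0$. Then $\rho(\cdot)r\in\mathcal K$. Ideals of $D$ are generated by projections, so the Hahn–Banach theorem gives $\alpha\in\overline{\mathcal K}$.

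Now take $\sum_l\gamma_l\in\mathcal K$, with data $\rho_l,r_l,m_l,c_{l,i},d_{l,i}$ ordered so that $m_1\le m_2\le\cdots$. Let $\mathcal F\subset C$ be finite and self-adjoint, and put $\mathcal G=\{c_{l,i}^*cc_{l',j}:c\in\mathcal F\}$. We construct successively partial isometries $w_l$ with $w_l^*w_l=r_l$ such that, for $x\in\mathcal G$,
$$w_l^*\beta(x)w_l\approx\rho_l(x)r_l,\qquad w_l^*\beta(x)w_{l'}=0\quad(l'<l),$$
with arbitrary accuracy in the first relation.

By excision [AAP], there is a positive contraction $b$ with $\rho_l(b)=1$ and $bxb\approx\rho_l(x)b^2$ on $\mathcal G$. For small $\delta>0$, the state $\rho_l$ does not vanish on $(b-1+\delta)_+$, so $\beta((b-1+\delta)_+)\notin D_{m_l}$. Thus there is a projection $r'$, whose rank is not $O(m_l)$, with $\|\beta(b)r'-r'\|\le\delta$. It satisfies $r'\beta(x)r'\approx\rho_l(x)r'$.

The ranges of the finitely many operators $\beta(x)w_{l'}$ with $l'<l$ have total dimension $O(m_l)$. So $r'$ has a subprojection of rank $m_l$ orthogonal to all of them. Take this as the range of $w_l$.

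The element $s=\sum_{l,i}\beta(c_{l,i})w_ld_{l,i}$ satisfies $s^*\beta(c)s\approx\sum_l\gamma_l(c)$ on $\mathcal F$. Hence $\alpha$ is a point-norm limit of maps $s^*\beta(\cdot)s$. To control the norm, let $e$ belong to an approximate unit of $C$, approximate $\alpha$ on $e\mathcal Fe\cup\{e^2\}$, and replace $s$ by $\beta(e)s$. Then $\|\beta(e)s\|^2\approx\|\alpha(e^2)\|\le1$. Saturation finishes the proof. ∎

## 4. Multiplicative models at all scales

**Lemma 4.1.** *Let $J$ be separable and nuclear, $m\ne0$, and $\alpha,\beta:J\to D_m/D_m^0$ be $*$-homomorphisms with $\tau_m\alpha=\tau_m\beta$. Then $\beta=w\alpha(\cdot)w^*$ for a unitary $w\in\mathfrak B$.*

*Proof.* Let $e\in J$ be strictly positive, and let $J_\varepsilon$ be the hereditary subalgebra generated by $(e-\varepsilon)_+$. Both maps send $J_\varepsilon$ into $r(D_m/D_m^0)r$, for some projection $r$ whose rank is at least $m$ and is $O(m)$. This corner is a tracial ultraproduct of matrix algebras.

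By Connes' theorem, $*$-homomorphisms from a separable nuclear algebra into such an ultraproduct are unitarily equivalent when they induce the same trace (see [Sch, §1]). Lift the unitary to $rDr$ and add $1-r$. Since $\bigcup_\varepsilon J_\varepsilon$ is dense in $J$, saturation applies. ∎

**Proposition 4.2.** *Let $A$ be nuclear with (Q), and $\pi:A\to\mathfrak B$ a unital $*$-homomorphism. Let $y,z\in D\cap\pi(A)'$ be positive contractions with $zy=y$. Given a sequence $m_i\in\mathbf N$, put $I_i=\{a:z\pi(a)\in D_{m_i}\}$, and suppose that*
$$(y-y^2)\pi(I_i)\subset D^0_{m_i}\quad\text{for all }i.$$
*Then there are a $*$-homomorphism $\sigma:A\to D$ and a contraction $v\in D$ such that $\sigma(a)v=v\pi(a)$ for all $a\in A$, and*
$$(v^*v-y)\pi(I_i)\subset D^0_{m_i},\qquad(vv^*-1)\sigma(I_i)\subset D^0_{m_i}\quad\text{for all }i.\tag{4.1}$$

*Proof.* By saturation it suffices to treat finitely many $i$. Ranks that are $O$ of each other give the same conditions. So we may list the nonzero ranks as $m_1\gg\dots\gg m_r$. The map $\sigma$ constructed below vanishes on $\{a:z\pi(a)=0\}$, which gives (4.1) for the rank $0$.

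The map $\alpha_i:I_i\to D_{m_i}/D_{m_i}^0$ induced by $a\mapsto y\pi(a)$ is a $*$-homomorphism. Thus $\tau^i=\tau_{m_i}\alpha_i$ is a trace on the ideal $I_i$, and $I_{i+1}\subset N_{\tau^i}$.

*Construction of $\sigma$.* We claim that there are $*$-homomorphisms $\sigma_i:A\to D$ with
$$\sigma_i(N_{\tau^i})=0,\quad\sigma_i(I_i)\subset D_{m_i},\quad\tau_{m_i}\sigma_i|_{I_i}=\tau^i,\quad\sigma_i(1)\in D^0_{m_{i-1}}\ \text{ if }i>1.$$

Suppose first that $m_i$ is infinite. Take one of the maps in Definition 1.1 for $\tau^i$, with its normalizing integer $m^\circ$, and amplify it $\lfloor m_i/m^\circ\rfloor$ times. The result has rank $O(m_i)$, so it meets the last condition exactly. These maps satisfy multiplicativity, vanishing on $N_{\tau^i}$, and the trace identities for cut-downs, to arbitrary accuracy on finite sets. Saturation and (2.1) give $\sigma_i$.

Suppose next that $m_i$ is finite. Then $D_{m_i}^0=0$, and $D_{m_i}$ is the algebra of compact operators on the Hilbert space ultrapower of $H$. On its essential subspace, $\alpha_i$ is a countable direct sum of irreducible representations. Its canonical extension to $A$ is therefore quasidiagonal. The corresponding finite-rank compressions are asymptotically multiplicative on $A$ and converge in norm to $\alpha_i$ on $I_i$. Saturation again gives $\sigma_i$.

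Put $\sigma=\bigoplus_i\sigma_i$. On $I_i$, the summands with index less than $i$ vanish, and those with index greater than $i$ take values in $D^0_{m_i}$. Lemma 4.1 gives unitaries $w_i$ with
$$\sigma(a)w_i\equiv w_iy\pi(a)\pmod{D^0_{m_i}}\qquad(a\in I_i).\tag{4.2}$$

*Construction of $v$.* We use induction, starting from $v=0$. Suppose the contraction $v$ intertwines $\pi$ and $\sigma$ and satisfies (4.1) at all indices below $i$. For positive contractions $e\in I_i$ and $f\in D^0_{m_i}$, put
$$v'=\sigma(e)^{1/2}(1-f)w_iy\,\pi(e)^{1/2}+\sigma(1-e)^{1/2}v\,\pi(1-e)^{1/2}.$$
This is a contraction. The second term equals $\sigma(1-e)v$, so $v'-v\in D_{m_i}$.

Modulo $D^0_{m_i}$, the first term equals both $\sigma(e)w_i$ and $w_iy\pi(e)$. Its intertwining defect at $a\in A$ is therefore $\sigma(ae-ea)w_i$ modulo $D^0_{m_i}$. As $f$ runs through a quasicentral approximate unit of $D^0_{m_i}$, we get
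$$\limsup_f\|\sigma(a)v'-v'\pi(a)\|\le2\|ae-ea\|.$$

Now let $e$ run through a quasicentral approximate unit of $I_i$, and apply saturation. We obtain an exact intertwining contraction $v'$ such that $v'-v\in D^0_{m_j}$ for $j<i$, and
$$v'\pi(a)=\sigma(a)v'\equiv\sigma(a)w_i\pmod{D^0_{m_i}}\qquad(a\in I_i).$$
The conditions at indices below $i$ persist. For $b,c\in I_i$, (4.2) gives
$$v'^*v'\pi(bc)=\pi(b)v'^*v'\pi(c)\equiv y^2\pi(bc)\equiv y\pi(bc),$$
$$v'v'^*\sigma(bc)=\sigma(b)v'v'^*\sigma(c)\equiv\sigma(bc).$$
This is (4.1) at index $i$. ∎

## 5. Proof of Theorem D

**Theorem 5.1.** *Let $A$ be nuclear with (Q), $\pi:A\to\mathfrak B$ a unital $*$-homomorphism, and $g\in D\cap\pi(A)'$ a positive contraction. For every integer $L\ge2$ there are positive contractions $X_0,X_1\in\overline{gDg}\cap\pi(A)'$ with finite spectrum such that $\|g-X_0-X_1\|\le4/L$.*

*Proof.* Let $\theta:C_0((0,1])\otimes A\to D$ be given by $\theta(f\otimes a)=f(g)\pi(a)$. Fix test pairs $(a_i,a_i')$ for $A$.

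**Step 1: choosing the cuts.** For $1\le l\le L$, choose continuous $f_l,f_l':[0,1]\to[0,1]$ with
$$f_l'=0\text{ on }[0,\tfrac{l-1}L],\qquad f_l'f_l=f_l,\qquad f_l=1\text{ on }[\tfrac{l-1/2}L,1].$$
Let $m_{l,i}$ be the rank of the projection (2.3) for the pair $\theta(f_l\otimes a_i)$, $\theta(f_l'\otimes a_i')$. Put
$$I_{l,i}=\{a\in A:f_l(g)\pi(a)\in D_{m_{l,i}}\},$$
so that $a_i\in I_{l,i}$.

Suppose $m=m_{l,i}\ne0$. Then $\theta(f_l'\otimes a_i')\notin D^0_m$. So there is an irreducible representation $\mathrm{ev}_{s_{l,i}}\otimes\rho_{l,i}$ that vanishes on $\theta^{-1}(D_m^0)$ and satisfies
$$s_{l,i}>(l-1)/L,\qquad\rho_{l,i}(a_i')\ne0 .$$
Also, for each $j$ with $a_j'\in I_{l,i}$, the functional $f\mapsto\tau_m(f(g)\pi(a_j))$ defines a measure on the interval $(\frac{l-1/2}L,\frac lL)$. This measure is finite, because $f_l(g)\pi(a_j')\in D_m$ acts as a unit on these elements.

Choose $t_l$ in that interval, different from every $s_{l',i}$ and from every atom of these countably many measures. Apply saturation to ever steeper ramp functions of $g$. We obtain positive contractions $y_l\in D\cap\pi(A)'$ such that, for $f\in C([0,1])$,
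$$y_lf(g)=f(g)\ \text{ if }\operatorname{supp}f\subset(t_l,1],\qquad y_lf(g)=0\ \text{ if }\operatorname{supp}f\subset[0,t_l).$$
It follows that $y_l\in\overline{gDg}$, $f_l(g)y_l=y_l$, and $y_ly_{l+1}=y_{l+1}$. Moreover $y_l-y_l^2\le f(g)$ whenever $f\ge0$ equals $1$ near $t_l$. Since $t_l$ is not an atom,
$$(y_l-y_l^2)\pi(I_{l,i})\subset D^0_{m_{l,i}}.\tag{5.1}$$
This also holds, trivially, when $m_{l,i}=0$.

Put $h=\sum_ly_l$. Then $y_l=\min(1,(h-l+1)_+)$. With $r_l(t)=\min(1,(Lt-l+1)_+)$ we have $r_{l+1}(g)\le y_l\le r_{l-1}(g)$. Summing over $l$ gives
$$\|h-Lg\|\le1.\tag{5.2}$$

Let $C=C_0((0,L],A)$, and define $\Theta:C\to D$ by $\Theta(f\otimes a)=f(h)\pi(a)$. For $l\ge2$ and $m_{l,i}\neq0$, let $j_{l,i}$ be the number of cuts $t_{l'}$ below $s_{l,i}$. Then $j_{l,i}\ge l-1$.

If $\chi$ is a narrow bump function at $s_{l,i}$, then $\chi(g)h=j_{l,i}\chi(g)$. Hence $\chi(g)\Theta(c)=\theta(\chi\otimes c(j_{l,i}))$ for $c\in C$. Therefore
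$$\Theta(c)\in D^0_{m_{l,i}}\ \Longrightarrow\ \rho_{l,i}(c(j_{l,i}))=0.\tag{5.3}$$

**Step 2: projections up to small errors.** Fix $l\ge2$ and write $y=y_l$. By (5.1), Proposition 4.2 applies with $z=f_l(g)$ and gives $\sigma$ and $v$. Put
$$\pi_l=\pi\oplus\sigma,\qquad\xi=\begin{pmatrix}v^*\\(\sigma(1)-vv^*)^{1/2}\end{pmatrix},\qquad p=\xi\xi^*.$$
Since $\xi^*\xi=\sigma(1)$, the element $p$ is a projection. It commutes with $\pi_l(A)$. The set
$$\mathcal S=\{x\in M_2(D)\cap\pi_l(A)':\ x\pi_l(a_i)\in M_2(D^0_{m_{l,i}})\text{ for all }i\}$$
is a closed ideal of $M_2(\mathfrak B)\cap\pi_l(A)'$. By (4.1) it contains $p-y\oplus0$, and by (5.1) it contains $(y-y^2)\oplus0$.

Choose continuous functions $\phi,\phi_+,\phi_-:[0,1]\to[0,1]$ as follows:

- $\phi=0$ on $[0,\frac13]$ and $\phi=1$ on $[\frac23,1]$;
- $\phi_+=0$ on $[0,\frac23]$ and $\phi_+(1)=1$;
- $\phi_-=0$ on $[\frac13,1]$ and $\phi_-(0)=1$.

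Put $\phi_0=(1-\phi_+^2-\phi_-^2)^{1/2}$, which vanishes at $0$ and $1$. Define
$$\hat y_l=\phi(y),\qquad F_\pm=\phi_\pm(y\oplus0),\qquad d=p-\hat y_l\oplus0\in\mathcal S.$$
By saturation there is a positive contraction $e\in\mathcal S$ with $eF_\pm d=F_\pm d$. Let $\alpha_l=e\pi_l(\cdot)$. By (2.2), choose $n_i\ll m_{l,i}$ with $\alpha_l(a_i)\in M_2(D^0_{n_i})$.

**Step 3: room for the errors.** We claim there are $*$-homomorphisms $\kappa_{l,j}:A\to D$, for $l-1\le j\le L$, such that the maps
$$\kappa_l=\bigoplus_j\kappa_{l,j}:A\to D,\qquad K_l:C\to D,\quad K_l(c)=\bigoplus_j\kappa_{l,j}(c(j))$$
satisfy
$$\alpha_l\ll\kappa_l,\qquad K_l\ll\Theta.\tag{5.4}$$

For the first relation it suffices that, whenever $n_i\neq0$, the $n_i$-th singular value of $\kappa_l(a_i')$ is at least $\|\rho_{l,i}(a_i')\|/2$. Indeed, $\kappa_l(a_i')\in D_m$ then forces $n_i=O(m)$, so $\alpha_l(a_i)\in M_2(D_m^0)$. These $a_i$ have dense span in $\kappa_l^{-1}(D_m)$.

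By saturation, it is enough to handle finitely many $i$ with approximately multiplicative maps. For each such $i$, take $n_i$ copies of
$$c\mapsto R\,\rho_{l,i}(c(j_{l,i}))\,R,$$
where $R$ is a large finite-rank projection that almost commutes with a prescribed finite subset of $\rho_{l,i}(A)$. Such projections exist by strong quasidiagonality. The singular value condition holds for large $R$.

This map is $\ll\Theta$. To see it, let $m\in\mathbf N$. If $n_i\ll m$, its whole range lies in $D_m^0$. Otherwise $m=O(n_i)$, so $D_m\subset D^0_{m_{l,i}}$, and the map vanishes on $\Theta^{-1}(D_m)$ by (5.3). Taking the direct sum over the finitely many $i$ proves the claim.

Apply Lemma 3.1 to $K=\bigoplus_{l=2}^L(K_l\oplus K_l)\ll\Theta$. The resulting contraction $s$ satisfies
$$|\Theta(c)s-sK(c)|^2=K(c)^*(s^*s-1)K(c)\le0.$$
So $s$ intertwines $K$ and $\Theta$, and is isometric on the range of $K$.

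We thus obtain mutually orthogonal projections $q_l^+,q_l^-\in\overline{gDg}$, for $2\le l\le L$, that commute with $h$ and $\pi(A)$. On each $q_l^\pm$, the representation $\pi$ is a copy of $\kappa_l$, and $h$ has spectrum in $\{l-1,\dots,L\}$. Put $q_l=q_l^++q_l^-$ and $q=\sum_lq_l$.

Next apply Lemma 3.1 to $\alpha_l\ll\kappa_l$. This gives $1\times2$ matrices $S_\pm=q_l^\pm S_\pm$ over $D$ with
$$S_\pm^*\pi(a)S_\pm=e\pi_l(a)\qquad(a\in A).$$
Since $e$ commutes with $\pi_l(A)$, expanding $|\pi(a)S_\pm-S_\pm\pi_l(a)|^2$ shows that $\pi(a)S_\pm=S_\pm\pi_l(a)$.

**Step 4: exact projections.** For fixed $l\ge2$ define
$$Y_l=\hat y_l(1-q)+q_l^++\sum_{l'>l}q_{l'},\qquad W=\begin{pmatrix}\phi_0(y)&0\end{pmatrix}+S_+F_++S_-F_-,$$
$$P_l=Y_l+WdW^*.$$
The element $P_l$ commutes with $\pi(A)$.

Continuous functions of $h$ that vanish at the integers are orthogonal to $q$. So the three terms of $W$ have orthogonal ranges. Writing $\hat y=\hat y_l\oplus0$, we get
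$$W^*Wd=d,\qquad Y_lW=W\hat y,\qquad W(\hat y-\hat y^2)W^*=Y_l-Y_l^2 .$$
The identity $p^2=p$ reads $\hat yd+d\hat y+d^2=d+\hat y-\hat y^2$. Hence
$$P_l^2=Y_l^2+W(\hat yd+d\hat y+d^2)W^*=Y_l^2+WdW^*+Y_l-Y_l^2=P_l .$$

The difference $P_l-Y_l$ lies in the hereditary subalgebra $E_l\subset\overline{gDg}$ generated by $y_l-y_l^2+q_l$. These subalgebras are mutually orthogonal. For $l<l'$, the element $Y_l$ acts as a unit on $Y_{l'}$ and on $E_{l'}$, while $Y_{l'}E_l=0$. Therefore
$$P_2\ge P_3\ge\dots\ge P_L,\qquad\Big\|\sum_lP_l-\sum_lY_l\Big\|\le1 .$$

Set
$$X_0=\frac1L\sum_{l=2}^LP_l,\qquad X_1=\frac1L\sum_{l=2}^L(h-l+1)q_l .$$
Both are positive contractions with finite spectrum in $\overline{gDg}\cap\pi(A)'$. Finally,
$$\sum_{l\ge2}Y_l+LX_1=\Big(\sum_{l\ge2}\hat y_l\Big)(1-q)+hq-\sum_{l\ge2}q_l^-,$$
and the right side is within $2$ of $h$. With (5.2), this gives $\|g-X_0-X_1\|\le4/L$. ∎

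**Proof of Theorem D.** By a diagonal argument, it suffices to fix a finite set and a tolerance and to find the decomposition for all large $k$. We may treat the matrix blocks of $F_k$ separately. If the assertion fails, pass to a subsequence and choose a bad block $M_{N_k}$ for each $k$. These give an order zero map $\psi:A\to\prod_\omega M_{N_k}$.

By Stinespring's theorem, $\psi=V^*\pi(\cdot)V$, where $\pi=(\pi_k)$ is a sequence of unital representations on $H$ and $V_k:\mathbb C^{N_k}\to H$ are contractions. Put $g=VV^*\in D$.

The order zero identity $\psi(a)\psi(b)=\psi(1)\psi(ab)$ (see [CW1]) gives $|\pi(a)V\psi(1)-V\psi(a)|^2=0$. Thus $\pi(a)g^2=g\pi(a)g$ for all $a$. Taking adjoints shows that $g^2$, and hence $g$, commutes with $\pi(A)$.

Write $V_k=g_k^{1/2}U_k$, where $U_k$ is an isometry whose range contains that of $g_k$. Then $\psi(a)=U^*g\pi(a)U$.

Apply Theorem 5.1 with $L$ large, and write $X_\nu=\sum_j\lambda_jp_j$ with $\lambda_j\in(0,1]$ and orthogonal projections $p_j\in\pi(A)'$. Lift the $p_j$ to orthogonal projections $p_{j,k}\le U_kU_k^*$. Put
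$$\sigma_k^\nu(a)=\bigoplus_jp_{j,k}\pi_k(a)p_{j,k},\qquad\chi_k^\nu\Big(\bigoplus_jx_j\Big)=\sum_j\lambda_jU_k^*x_jU_k .$$
These give the required decomposition for $\omega$-almost all $k$, a contradiction. ∎

## 6. Proof of Theorem A

**Sufficiency.** Suppose $\dim_{\rm nuc}A=n$ and $A$ has (Q). Choose approximations $\sum_{i=0}^n\varphi_k^i\psi_k^i\to\mathrm{id}_A$ with each $(\psi^i_k)_k$ asymptotically order zero [WZ10, Prop. 3.2]. Apply Theorem D to each of these sequences.

We obtain approximations whose downward map $\bigoplus_{i,\nu}\sigma_k^{i,\nu}$ is unital, and whose upward map is the sum of the $2(n+1)$ order zero maps $\varphi_k^i\chi_k^{i,\nu}$. The value of the upward map at $1$ tends to $1$, so its norm tends to $1$. After rescaling, $\mathrm{dr}\,A\le2n+1$.

**Necessity.** Suppose $\mathrm{dr}\,A\le n$. Strong quasidiagonality is [KW, Thm. 5.3]. Let $(I,\tau)$ be a trace on an ideal. Decomposition rank passes to quotients, so we may assume $N_\tau=0$. Extend $\tau$ by $\infty$ outside $I_+$, and write $d_\tau(x)=\lim_j\tau(x^{1/j})$.

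Take approximations $(F_k,\psi_k,\varphi_k=\sum_i\varphi_k^i)$ with $\varphi_k$ contractive and $\psi_k$ asymptotically multiplicative [KW, Prop. 5.1]. Put $h_k^i=\varphi_k^i(1)$. In the sequence algebras, $\psi(A)$ lies in the multiplicative domain of $\varphi$. Hence
$$\varphi_k^i\psi_k(a)-h_k^ia\to0,\qquad[h_k^i,a]\to0,\qquad\sum_ih_k^i\to1 .$$

Fix a positive contraction $a\in I$ and $\varepsilon,\delta>0$. Put $b=(a-\varepsilon)_+$ and $b'=f_\varepsilon(a)$, with $f_\varepsilon$ as in §2. Then $d_\tau(b')<\infty$. Using order zero functional calculus, define
$$x_k^i=(\varphi_k^i-\delta)_+\big((\psi_k(a)-\varepsilon)_+\big),\qquad y_k^i=b^{1/2}(h_k^i-\delta)_+b^{1/2}.$$
Then $\|x_k^i-y_k^i\|\to0$. For large $k$ we have the Cuntz comparisons
$$x_k^i\precsim\big(\varphi_k^i(f_\varepsilon(\psi_k(a)))-\delta\big)_+\precsim b',\qquad y_k^i\precsim b'.$$
So (2.1) gives $|\tau(x_k^i)-\tau(y_k^i)|\le\|x_k^i-y_k^i\|\,d_\tau(b')\to0$.

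The $[0,\infty]$-valued traces $T_k=\sum_i\tau\circ(\varphi_k^i-\delta)_+$ on $F_k$ therefore satisfy
$$\limsup_k\big|T_k((\psi_k(a)-\varepsilon)_+)-\tau(b)\big|\le(n+1)\delta\,\tau(b).$$

Given finitely many pairs $(a,\varepsilon)$, take $\delta$ small and then $k$ large. The elements $(\psi_k(a)-\varepsilon)_+$ vanish in all blocks of infinite $T_k$-weight, so we discard those blocks. Approximate the remaining weights by fractions with a common denominator, and repeat each block as often as its numerator prescribes. A diagonal argument now gives the maps of Definition 1.1. ∎

## 7. The index criterion

**Proposition 7.1.** *If $\tau$ is quasidiagonal relative to $A$, then $\mathrm{ind}_\tau=0$.*

*Proof.* The maps $\sigma_k$ induce a $*$-homomorphism $\sigma:A\to D$ with $\sigma(I)\subset D_m$ and $\tau_m\sigma|_I=\tau$, where $m=(m_k)$. The corner $M=\sigma(1)D\sigma(1)$ is an ultraproduct of matrix algebras. Every matrix over $M$ has a polar decomposition with unitary part, so unitary matrices over $M/(M\cap D_m)$ lift to unitaries. The boundary map of this extension vanishes, and naturality gives the result. ∎

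The converse follows the extension-theoretic method of [BD].

**Proposition 7.2.** *Let $A$ be nuclear and $(I,\tau)$ a trace on an ideal. Suppose that $A/I$ is quasidiagonal, that $A/I$ and $I/N_\tau$ satisfy the UCT, and that $\mathrm{ind}_\tau=0$. Then $\tau$ is quasidiagonal relative to $A$.*

*Proof.* We may assume $N_\tau=0$ and $I\ne0$.

We use the following consequence of [TWW] and [Sch]. A separable unital nuclear UCT algebra with a faithful tracial state has a trace-preserving embedding into a simple unital AF algebra $B$ whose unique trace $\tau_B$ identifies $K_0(B)$ with a $\mathbb Q$-subspace of $\mathbb R$.

Let $a\in I$ be strictly positive and let $\mathcal Q$ be the universal UHF algebra. Choose nonzero orthogonal projections $e_j\in\mathcal Q$ with
$$\sum_jd_\tau((a-1/j)_+)\,\tau_{\mathcal Q}(e_j)<1.$$
The element $\sum_j2^{-j}(a-1/j)_+\otimes e_j$ generates a full hereditary subalgebra $E\subset I\otimes\mathcal Q$, on which $\tau\otimes\tau_{\mathcal Q}$ is faithful of norm less than $1$. Embed the unitization of $E$ in an algebra $B$ as above.

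Brown's stable isomorphism $I\otimes\mathcal Q\otimes K(H)\cong E\otimes K(H)$ is implemented by a partial isometry, so it preserves traces. We obtain a trace-preserving embedding $\iota:I\to B\otimes K(H)$.

The ideal $I$ acts nondegenerately by compact operators on the countably generated Hilbert module $\overline{\iota(I)\ell^2(B)}$. This action extends to $A$. Kasparov's stabilization theorem gives a $*$-homomorphism $\pi:A\to\mathcal M(B\otimes K(H))$ whose restriction to $I$ is a trace-preserving map into $B\otimes K(H)$.

Thus $\pi$ defines a class in $\mathrm{Ext}(A/I,B)$. Since $K_0(B)$ is divisible and $K_1(B)=0$, the UCT identifies this group with $\mathrm{Hom}(K_1(A/I),K_0(B))$. Our class corresponds to $\mathrm{ind}_\tau$, so it is zero.

Let $\rho$ be a faithful representation of $A/I$ of infinite multiplicity, plus an infinite-dimensional zero representation. By Kasparov's absorption theorem [Ka], $\pi\oplus(1\otimes\rho)$ is unitarily equivalent to a map $\pi'$ with
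$$\pi'(x)-1\otimes\rho(x)\in B\otimes K(H)\qquad(x\in A).$$
The map $\pi'$ is still trace-preserving on $I$.

By Voiculescu's theorem, there are finite-rank projections $R_k\uparrow1$ that asymptotically commute with $\rho$. The projections $1\otimes R_k$ form an approximate unit of $B\otimes K(H)$, so they asymptotically commute with $\pi'$. The compressions of $\pi'$ by them are asymptotically multiplicative on $A$ and converge in norm to $\pi'$ on $I$.

Compose these compressions with conditional expectations onto large finite-dimensional subalgebras of $B\otimes K(H)$. Then (2.1), and rational approximation of weights as in §6, give Definition 1.1. ∎

**Proof of Theorem B.** Either side of the equivalence makes $A$ nuclear. Each $I/N_\tau$ then satisfies the UCT, by the two-out-of-three property. Quotients of strongly quasidiagonal algebras are quasidiagonal. Now combine Theorem A with Propositions 7.1 and 7.2. ∎

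**Corollary 7.3.** *A separable type I C\*-algebra has finite decomposition rank if and only if it has finite nuclear dimension and is strongly quasidiagonal. In particular, the two finiteness conditions agree for separable liminal algebras.*

*Proof.* After unitizing, all quotients are type I and so satisfy the UCT. A trace on an ideal has the form $\int\mathrm{Tr}\circ\rho\,d\mu(\rho)$ over irreducible representations [Di, §8.8]. So $\mathrm{ind}_\tau$ is an integral of Fredholm indices, and these vanish in quasidiagonal representations. ∎

**Corollary 7.4** (using [OAI]). *A nuclear $\mathcal Z$-stable algebra $A$ has finite decomposition rank if and only if all its quotients are quasidiagonal and all traces on ideals are quasidiagonal relative to $A$. In that case $\mathrm{dr}\,A\le3$.*

*Proof.* By [OAI], $\dim_{\rm nuc}A\le1$. Irreducible images of $A$ contain no nonzero compact operators. So by Voiculescu's theorem, strong quasidiagonality is equivalent to quasidiagonality of all quotients. Apply Theorem A. ∎

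Nothing else in this paper depends on [OAI].

## 8. Examples

**Example 8.1 (the index is a further obstruction).** Let $I$ be the simple stable AF algebra with $K_0(I)=\mathbb Q^2$, strictly ordered. Let $\tau_1,\tau_2$ be the traces given by the two coordinates. Choose a unitary $u\in\mathcal M(I)/I$ with index $(1,-1)$, and let $A\subset\mathcal M(I)$ be the preimage of $C^*(u)\cong C(\mathbb T)$.

Then $\dim_{\rm nuc}A\le2$ by [WZ10, Prop. 2.9], and all quotients satisfy the UCT. Every tracial state vanishes on the stable ideal $I$, so all tracial states on all quotients are quasidiagonal.

The trace $\tau_1+\tau_2$ has index zero. Proposition 7.2 gives a $*$-homomorphism from $A$ to an ultraproduct of matrix algebras that is nonzero on the simple essential ideal $I$. It is injective, so $A$ is quasidiagonal. An irreducible representation of $A$ is either a character or faithful with no nonzero compact operators in its image. Hence $A$ is strongly quasidiagonal.

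But $\mathrm{ind}_{\tau_1}[u]=1$, so $\mathrm{dr}\,A=\infty$.

### Proof of Theorem C

Write $A=C^*(G)=C(X)\rtimes\Gamma$, where $X=\widehat{\mathcal O}=\mathbb R^3/\Lambda$. Here $\Lambda$ is a fractional ideal, embedded by the three real places, so its nonzero vectors have no zero coordinate.

The group $\Gamma$ acts by positive diagonal matrices of determinant $1$. By Dirichlet's unit theorem, their logarithms form a lattice in the plane of vectors with coordinate sum $0$. No $\gamma\ne1$ has $1$ as an eigenvalue. In particular the polycyclic group $G$ has exponential growth. By [EW, Theorem A], $\dim_{\rm nuc}A<\infty$.

**Ideals.** This step follows Eckhardt [E], who showed that groups of this kind are strongly quasidiagonal. By Berend's theorem [Be], every proper closed $\Gamma$-invariant subset of $X$ is finite. The action is topologically free, so every nonzero ideal of $A$ meets $C(X)$ nontrivially. It therefore contains $C_0(X\setminus S)$ for some finite invariant set $S$.

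Hence all proper quotients of $A$ are subhomogeneous, and $A$ has no elementary ideal. The algebra $A$ itself satisfies the UCT and is quasidiagonal [TWW]. It follows that all quotients satisfy the UCT and, by Voiculescu's theorem, that $A$ is strongly quasidiagonal.

By Theorem B, it remains to prove $\mathrm{ind}_\tau=0$ for each $(I,\tau)$ with $0\ne I\ne A$.

**Set-up.** Choose $S$ as above with $C_0(X\setminus S)\subset I$. Let $M$ be the von Neumann algebra generated by $I$ in the representation associated to $\tau$, with its faithful normal semifinite trace $\tau$. The representation extends to $A$. The formula $\mu(E)=\tau(1_E)$ defines an invariant measure on $X\setminus S$ that is finite on compact sets.

Any class in $K_1(A/I)$ is represented by an element
$$v=\sum_{\gamma\in F}f_\gamma u_\gamma,\qquad f_\gamma\in M_r(C(X)),$$
that is invertible modulo $I$, with $F\subset\Gamma$ finite and symmetric. Its index is the Breuer index $\tau(\ker v)-\tau(\ker v^*)$ in $M_r(M)$. This index is unchanged by $\tau$-compact perturbations [PR].

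**Claim.** *For $s\in S$ and each coordinate plane $\Pi\subset\mathbb R^3$, the set $s+(\Pi\setminus\{0\})$ is $\mu$-null.*

Let $\Gamma_0$ be the finite-index subgroup fixing $S$ pointwise, and say $\Pi=\{x_3=0\}$. The map $x\mapsto s+x$ from $\Pi$ to $X$ is injective and $\Gamma_0$-equivariant. Since $0$ is the only fixed point in $\Pi$, the image meets $S$ only in $s$. So $\mu$ pulls back to a $\Gamma_0$-invariant measure $\nu$ on $\Pi\setminus\{0\}$. It is finite on compact sets, because some element of $\Gamma_0$ contracts $\Pi$.

On each open quadrant, $\Gamma_0$ acts in logarithmic coordinates by a lattice of translations. So a small compact subset of the quadrant has infinitely many disjoint translates inside one compact set of the form $\{c^{-1}\le|x_1|\le c,\ |x_2|\le c\}$. It must therefore be null.

On a half-axis, $\Gamma_0\cong\mathbb Z^2$ acts faithfully by dilations, and these form a dense group. So $\nu=\lambda\,dt/t$ there, for some $\lambda\ge0$. Let $Y\subset X\setminus S$ be a compact neighbourhood of a point of the corresponding half-line in $X$. Linear flows on a torus are almost periodic, so the half-line lies in $Y$ for a set of times of positive lower density. That set has infinite $dt/t$-measure. Since $\mu(Y)<\infty$, we get $\lambda=0$. This proves the claim.

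**Vanishing of the index.** Choose open cubes $B\subset B'$ about $0$ such that $\gamma B\subset B'$ for $\gamma\in F$, and such that the sets $s+B'$, for $s\in S$, are embedded and disjoint. Put $U=S+B$. The projection $1_{X\setminus U}$ has finite trace. So the index of $v$ equals that of $v_U=1_Uv1_U$ in the corner cut by $1_U$.

Let
$$U_j=\{s+x:\ s\in S,\ x\in B,\ |x_1x_2x_3|\ge1/j\}.$$
These sets are relatively compact in $X\setminus S$, so each $1_{U_j}$ has finite trace. If $\gamma\in F$ maps a point $s+x\in U$ into $U$, then $\gamma x\in B$, and $\gamma$ preserves the product $x_1x_2x_3$. Hence $1_{U_j}$ commutes with $v_U$. In this finite corner, the kernels of $v_U$ and $v_U^*$ have equal trace.

The same is true under the central projection $1_S$. Indeed, $1_SM$ is generated by a representation of the subhomogeneous algebra $C(S)\rtimes\Gamma$, so it is a finite von Neumann algebra.

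By the claim, $1_S+1_{U_j}$ increases to $1_U$. Normality of $\tau$ gives $\mathrm{ind}_\tau[v]=0$. Theorem B now shows that $\mathrm{dr}\,C^*(G)<\infty$. ∎
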